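# Freiman's 3k−4 conjecture for large sets in torsion-free groups and for all sets in left-orderable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freiman conjectured that a k-element subset A of a torsion-free group with |A²| ≤ 3k−4 lies in a progression of length at most 2k−3. We prove this for all k above an absolute constant, and for every k in left-orderable groups. We obtain the sharp length and the version for two sets. We also show that doubling at most 4−ε forces a set into boundedly many cosets of a cyclic subgroup. The proof for large sets adapts Jin's nonstandard method for exact inverse theorems in the integers.

## 1. Introduction

Freiman's 3k−4 theorem says that a set A of k integers with |A+A| ≤ 3k−4 lies in an arithmetic progression with at most |A+A|−k+1 terms. He conjectured that commutativity is unnecessary.

**Conjecture** (Freiman; see [BPS, Conjecture 1]). If A is a subset of a torsion-free group with |A| = k ≥ 4 and |A²| ≤ 3k−4, then A is covered by a progression {a, ag, ag², …} of length at most 2k−3.

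In [BPS] the elements a and g are required to commute. One must also allow aga⁻¹ = g⁻¹. Indeed, in the Klein bottle group ⟨a,g | aga⁻¹ = g⁻¹⟩, the noncommuting set A = {a, ag, …, ag^{k−1}} has |A²| = 2k−1.

### Previous results

Kemperman [K] proved that finite nonempty subsets of a torsion-free group satisfy

$$|AB|\ge |A|+|B|-1. \tag{1}$$

Brailovsky and Freiman [BF] determined the cases of equality. Hamidoune, Lladó and Serra [HLS] proved |AB| ≥ |A|+|B|+1 when |B| ≥ 4 and A is not in a coset of a cyclic subgroup.

The best general result I know is due to Böröczky, Pálfy and Serra [BPS]. They prove the conjecture when k ≥ 6⁶ and

$$|A^2|\le 2k+2^{-5/6}k^{1/6}-3.$$

In unique product groups, which include left-orderable groups, they improve the exponent 1/6 to 1/3. See [AJ] for small sets in such groups.

Freiman, Herzog, Longobardi and Maj [FHLM] proved the conjecture in bi-orderable groups. For one-sided orders there are results under additional hypotheses on the set [MN].

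### New results

A *line* is a coset of a cyclic subgroup; left and right cosets give the same notion. A pair (A,B) is *aligned* if A ⊆ aK and B ⊆ Kb for one cyclic subgroup K and some a, b.

**Theorem A.** There is an absolute constant k₀ with the following property. Let A, B be finite nonempty subsets of a torsion-free group G. Assume that

- (a) G is left-orderable, or
- (b) |A|+|B| ≥ k₀.

If (A,B) is not aligned, then

$$|AB|\ge |A|+|B|+\min(|A|,|B|)-3. \tag{2}$$

In ℤ² this is Ruzsa's inequality [R]. Equality holds for A = B = {0,1}×{1,…,n}.

**Theorem B (the 3k−4 theorem).** Assume (a) or (b). If |AB| ≤ |A|+|B|+min(|A|,|B|)−4, then there are a, b, g ∈ G with

$$A\subseteq\{ag^i:0\le i\le |AB|-|B|\},\qquad B\subseteq\{g^ib:0\le i\le |AB|-|A|\}.$$

If A = B, one can also arrange that aga⁻¹ = g^{±1}.

**Theorem C.** For ε > 0 and R ≥ 1 there is m with the following property. Let A, B be finite nonempty subsets of a torsion-free group with 1/R ≤ |B|/|A| ≤ R and

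$$|AB|\le |A|+|B|+(2-\varepsilon)\sqrt{|A||B|}.$$

Then there is a cyclic subgroup K such that A meets at most m left cosets of K and B meets at most m right cosets of K.

Large squares in ℤ² show that the constant 2 is optimal.

**Theorem D.** There is ε > 0 such that every sufficiently large finite subset A of a torsion-free group with |A²| ≤ (3+ε)|A| is covered by two lines.

Theorem B settles the conjecture for all but finitely many k, uniformly in the group. It leaves open sets of bounded size in groups that are not left-orderable. The constant k₀ is ineffective.

### Method

Jin [J] proved an exact inverse theorem for integer sets of doubling at most 3+ε by the following scheme:

1. Take a hyperfinite counterexample and confine it by a coarse structure theorem.
2. Analyse it up to infinitesimal relative error with a Kneser-type theorem. Pieces of negligible size are retained, because they can contribute substantially to the sumset.
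3. Count exactly in the few configurations that survive.

We follow this scheme. Theorem C replaces the Freiman–Bilu theorem. Jin's Kneser-type lemma depends on the order of ℤ, so we replace it by a weighted inequality in a quotient group (Proposition 5). Negligible pieces appear there as points of weight zero. The surviving configurations lie in metacyclic groups, where Theorem A(a) supplies the exact count.

## 2. Preliminaries

We use (1), the planar Brunn–Minkowski inequality for convex bodies with its equality case, and the following published results.

**(F1)** [F, LS, St] If finite nonempty X, Y ⊂ ℤ satisfy |X+Y| ≤ |X|+|Y|+min(|X|,|Y|)−4, then they lie in arithmetic progressions with a common difference. These have at most |X+Y|−|Y|+1 and |X+Y|−|X|+1 terms, respectively.

**(F2)** (Freiman; see [TV].) If 0 ∈ T ⊂ ℤ and |T+T| ≤ C|T|, then T ⊆ {∑_{l≤d} n_l v_l : |n_l| ≤ L_l}, where d and ∏(2L_l+1)/|T| are bounded in terms of C. We also use Ruzsa's inequality |U+V||W| ≤ |U+W||V+W| for finite subsets of ℤ.

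**(F3)** [T, Theorem 4.6] If |AB| ≤ C√(|A||B|), then A ⊆ ES and B ⊆ SE, where |E| = O_C(1) and S is an O_C(1)-approximate group of size O_C(√(|A||B|)). In particular 1 ∈ S = S⁻¹ and |Sⁿ| = O_{C,n}(|S|).

**(F4)** [BGT, Theorem 1.6] A finite C-approximate group in a torsion-free group is covered by O_C(1) left cosets of a nilpotent subgroup of class O_C(1).

**(F5)** [Sa] If T = T⁻¹ and |T²| ≤ C|T|, then for each n there is U = U⁻¹ containing 1, with Uⁿ ⊆ T⁴ and |U| ≫_{C,n} |T|.

We also use some standard group theory. A torsion-free virtually cyclic group is cyclic. Hence a torsion-free metacyclic group is either cyclic or an extension of ℤ by ℤ, and so is left-orderable. The centre of a finitely generated torsion-free nilpotent group is free abelian of finite rank, and the quotient by the centre is torsion-free.

Replacing (A,B) by (xA,By) or by (B⁻¹,A⁻¹) preserves alignment and the size of the product set. Throughout, G is torsion-free.

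**Lemma 1.** If B lies in one right coset of a subgroup K and A meets at least two left cosets of K, then |AB| ≥ |A|+2|B|−2. In particular, this holds if B lies in a line and (A,B) is not aligned. The symmetric statements also hold.

*Proof.* Let A′ be the part of A in one left coset that it meets. Then A′B and (A∖A′)B are disjoint. Apply (1) to each. ∎

Call a pair *bad* if it is not aligned and violates (2). By Lemma 1, **neither member of a bad pair lies in a line**.

*Proof of Theorem B from Theorem A.* The pair is aligned, so the first assertion follows from (F1).

Suppose A = B. The groups K = ⟨AA⁻¹⟩ and K′ = ⟨A⁻¹A⟩ are cyclic. Since A lies in one right coset of K, Lemma 1 puts it in one left coset of K. Thus K′ ⊆ K, and by symmetry K′ = K. For a ∈ A we have aK′a⁻¹ = K. So every element of aK acts on K as the identity or as inversion. Now apply (F1) inside K. ∎

## 3. Left-orderable groups: proof of Theorem A(a)

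Let < be a left-invariant total order on G. Suppose that (A,B) is a bad pair with |A|+|B| minimal. Then (2) holds for every smaller pair with at least one member not contained in a line.

Let b = max B, and choose a ∈ A with ab = max Ab. Replace (A,B) by (a⁻¹A, Bb⁻¹), and replace the order by the left-invariant order in which x precedes y when xb < yb. We may thus assume that max A = max B = 1. Then

$$ab\le a\quad(a\in A,\ b\in B),\qquad\text{with equality only if } b=1.$$

In particular, 1 = 1·1 is uniquely represented in AB. If the two sets had different sizes, deleting 1 from the larger would give a smaller bad pair. So |A| = |B| = k ≥ 3 and |AB| ≤ 3k−4. Minimality gives:

(∗) Deleting j elements from one of the sets, where 1 ≤ j < k, removes at most 2j−1 products.

Write A = {1 = a₁ > a₂ > … > a_k} and B = {1 = b₁ > b₂ > … > b_k}. Put A° = A∖{1} and B° = B∖{1}.

**Step 1: the second elements agree.** By (∗), b₂ ∈ A°B, so b₂ ≤ a₂. Also by (∗), a₂ = ab for some a ∈ A and b ∈ B°. Here a > a₂, so a = 1 and a₂ ≤ b₂. Write g = a₂ = b₂.

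Suppose that A° ⊆ gK′ and B° ⊆ K′g with K′ cyclic. Then 1 ∉ gK′, since A is not in a line. So {1}, B° and A°B° are disjoint, and

|AB| ≥ 1+(k−1)+(2k−3) = 3k−3,

a contradiction. Thus (A°,B°) is not aligned, and |A°B°| ≥ 3k−6. All elements of A°B° are less than g. Hence

$$AB=A^\circ B^\circ\cup\{1,g\}. \tag{3}$$

**Step 2: every element is a power of g or lies below all powers of g.** Put

K = ⟨g⟩, L = {x ∈ G : x < gⁿ for all n ∈ ℤ}.

The set L is downward closed, is disjoint from K, and satisfies KL = L. We claim that A∪B ⊆ K∪L.

Otherwise the largest element x of (A∪B)∖K satisfies g^{m+1} < x < g^m for some m ≥ 0. By (3), x = ab with a ∈ A° and b ∈ B°. Since a > x, we have a = gⁿ with n ≥ 1. Then b ∉ K and

b = g^{−n}x > g^{m+1−n} ≥ g^m > x.

This contradicts the choice of x and proves the claim.

Consequently a product ab lies in L unless both factors lie in K. Let r = |A∩K| and r′ = |B∩K|; both are less than k. Deleting either A∩K or B∩K removes at least r+r′−1 products. By (∗), r = r′.

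**Step 3: a smaller bad pair.** Put A_j = {a_j, …, a_k} and

s_j = |A_jB| − (k+2|A_j|−3).

Minimality gives s_j ≥ 0 for j ≥ 2. Step 2 gives |A_{r+1}B| ≤ 3k−4−(2r−1), so s_{r+1} = 0. On the other hand s_k = 1. Choose j with r+1 ≤ j < k and s_j = 0 < s_{j+1}.

Then |A_jB|−|A_{j+1}B| ≤ 1. Since a_j ∉ A_{j+1}B, it follows that a_jg ∈ A_{j+1}B. Thus a_{j+1} ≥ a_jg.

Put A′ = a_j⁻¹A_j. This set has maximum 1 and at least two elements outside L. Moreover

|A′| ≤ k−r and |A′B| = k+2|A′|−3.

By Lemma 1, A′ is not in a line. Minimality therefore gives |A′B°| ≥ |A′B|−1, so A′B° = A′B∖{1}.

Thus each a ∈ A′∖{1} can be written as a′b with a′ ∈ A′, a′ > a and b ∈ B°. Descending induction now shows that A′ ⊆ K∪L. Indeed, if a ∉ L, then a′ ∉ L, so a′ ∈ K. Hence b ∉ L, so b ∈ K and a ∈ K.

It follows that |A′∩K| ≥ 2. So deleting B∩K from B removes at least r+1 elements of A′B, and

|A′(B∩L)| ≤ (k−r)+2|A′|−4.

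Since |A′| ≤ k−r = |B∩L|, the pair (A′, B∩L) is bad. This contradicts minimality. ∎

## 4. A weighted inequality in arbitrary groups

In this section Q is any group, possibly with torsion. Let X, Y ⊆ Q be finite and nonempty, with weights f: X → [0,∞) and h: Y → [0,∞). Zero weights are allowed. Let α, β be the total weights and M_f, M_h the maximum weights. Define

$$\Phi=\sum_{z\in XY}\ \max_{xy=z}\bigl(f(x)+h(y)\bigr),\qquad X_s=\{x\in X: f(x)\ge s\},\qquad Y_t=\{y\in Y:h(y)\ge t\}.$$

The summand at any z ∈ X_sY_t is at least s+t. Hence, for every monotone polygonal path γ from (0,0) to (M_f,M_h),

$$\Phi\ge\int_\gamma |X_sY_t|\,(ds+dt). \tag{4}$$

This is the level-set device familiar from proofs of the Brunn–Minkowski inequality.

**Lemma 2.** If Q is torsion-free, then Φ ≥ (√α+√β)² − M_f − M_h.

*Proof.* This is clear if either maximum is zero. Otherwise apply (1) along the straight path to get

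Φ ≥ (M_f+M_h)(α/M_f+β/M_h−1),

and use the Cauchy–Schwarz inequality. ∎

To handle torsion we use the atoms of Olson and Hamidoune [O, H]. Let κ(X) be the minimum of |XW|−|W| over finite nonempty W ⊆ Q. Call the minimisers *fragments* of X.

**Lemma 3.** Some finite subgroup H is a fragment of X, and every fragment W satisfies HW = W.

*Proof.* The function W ↦ |XW|−|W| is submodular, so a nonempty intersection of two fragments is a fragment. Right translates of fragments are fragments. Take a fragment H of least size containing 1. For a fragment W and w ∈ W, the set Hw∩W is a fragment, so Hw ⊆ W. Taking W = H shows that H is a subgroup. ∎

Call a set *narrow* if it lies in a coset of a finite subgroup, and *wide* otherwise.

**Lemma 4.** Let X be wide, and let H be as in Lemma 3.

1. κ(X) ≥ |X|/2, with equality only if X is a union of exactly two left cosets of H.
2. κ(X) ≥ |X′| for every narrow X′ ⊆ X.

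*Proof.* Let X meet m left cosets of H. Then m ≥ 2 and κ(X) = (m−1)|H|, which gives the first assertion.

For the second, translate so that X′ lies in a finite subgroup F. Suppose X′ meets m′ left cosets of H. Each contains at most |H∩F| points of X′.

- If m′ = 1, then |X′| ≤ |H| ≤ κ(X).
- If H ⊆ F, then m ≥ m′+1 because X ⊄ F. So κ(X) ≥ m′|H| ≥ |X′|.
- Otherwise m′ ≥ 2 and |H| ≥ 2|H∩F|. So κ(X) ≥ 2(m′−1)|H∩F| ≥ |X′|. ∎

**Proposition 5.** Suppose that X and Y are wide and that α, β > 0. Then

$$\Phi\ge\alpha+\beta+\sqrt{\alpha\beta}.$$

If Φ ≤ α+β+min(α,β), then the following hold.

1. X lies in two left cosets, and Y in two right cosets, of a finite subgroup.
2. The group Q₀ = ⟨X⁻¹X ∪ YY⁻¹⟩ has a finite normal subgroup with quotient ℤ or the infinite dihedral group D_∞.

*Proof.* Translate X on the left and Y on the right so that both weights attain their maximum at 1. Then Q₀ = ⟨X∪Y⟩.

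Put p(s) = κ(X_s) and q(t) = κ(Y_t⁻¹). These are nonincreasing, left-continuous step functions, and

$$|X_sY_t|\ge |X_s|+q(t),\qquad |X_sY_t|\ge |Y_t|+p(s). \tag{5}$$

Let P be the convex hull of {(s,u) : 0 ≤ s ≤ M_f, 0 ≤ u ≤ p(s)}. It is a polygon. Its upper boundary is the graph of a concave function p̂ that agrees with p at each vertex, including the endpoints. Define P′ and q̂ from q in the same way.

Let σ be the largest s for which X_s is wide. The polygon P contains the region under p on [0,σ]. It also contains the triangle with vertices (σ,0), (σ,p(σ)) and (M_f,0). The two parts of Lemma 4 give

$$\operatorname{area}P\ \ge\ \int_0^\sigma p(s)\,ds+\tfrac12p(\sigma)(M_f-\sigma)\ \ge\ \tfrac12\int_0^{M_f}|X_s|\,ds=\frac\alpha2. \tag{6}$$

Similarly, area P′ ≥ β/2.

Traverse the upper edges of P and P′ in order of decreasing slope, breaking ties arbitrarily. This defines a staircase path γ in the (s,t)-plane. Along it, the upper boundary of P+P′ has height p̂(s)+q̂(t) over s+t. While s moves, t is at a vertex, so q̂(t) = q(t). The same holds with the roles exchanged. Therefore

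$$\int_\gamma q(t)\,ds+p(s)\,dt=\operatorname{area}(P+P')-\operatorname{area}P-\operatorname{area}P'.$$

By (4), (5), (6) and the Brunn–Minkowski inequality,

$$\Phi\ge\alpha+\beta+2\sqrt{\operatorname{area}P\cdot\operatorname{area}P'}\ge\alpha+\beta+\sqrt{\alpha\beta}.$$

Now assume Φ ≤ α+β+min(α,β). Then α = β, and all these estimates are equalities, for every choice of γ as above. The polygons P and P′ are homothetic, have equal areas, and have the same lower left corner. So P = P′.

Equality in (6) forces p to have a constant value d on [0,σ]. It also forces P to be the possibly degenerate trapezoid with vertices (0,0), (M,0), (σ,d), (0,d), where M = M_f. The same description, with the same M, σ and d, holds for Y.

*Case σ = 0.* Equality in (6) shows that for 0 < s,t ≤ M the sets X_s and Y_t are fixed sets X′ and Y′ of size d.

Use the path (0,0) → (0,M) → (M,M). Equality in (4) and (5) says that the number of summands of Φ that are at least u equals 2d for almost every u ∈ (0,M), and equals d for almost every u ∈ (M,2M).

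The second count gives |X′Y′| = d. Both sets contain 1, so X′ = Y′ = X′Y′ is a finite subgroup F.

The first count gives |XF ∪ FY| ≤ 2d. Since X and Y are wide, XF = FY = F ∪ xF = F ∪ Fx for some x ∉ F. Thus x normalises F and Q₀ = ⟨F,x⟩. This group is infinite, so Q₀/F ≅ ℤ.

*Case σ > 0.* Equality in (6) gives |X_s| = 2d for 0 < s ≤ σ. Also |X| ≤ 2κ(X) = 2d. So X_s = X on [0,σ], and likewise Y_t = Y on [0,σ].

The path γ may begin with (0,0) → (0,σ). Equality then gives |XY| = |Y|+d = 3d, so Y is a fragment of X. By Lemmas 3 and 4,

X = H ∪ xH and Y = H ∪ Hy, with |H| = d.

Among the four sets H, xH, Hy and xHy, only two pairs can meet. Hence

|H ∩ xHy| + |xH ∩ Hy| = d.

Each of these intersections is empty or a coset of D = H ∩ xHx⁻¹. At least one is nonempty, so Q₀ = ⟨H,x⟩. If D = H, then H is normal in Q₀ and Q₀/H ≅ ℤ.

Otherwise [H:D] = 2 and both intersections are nonempty. Then HxH = HyH = Hx⁻¹H, and this set consists of two left cosets of H. Join uH to vH when u⁻¹v ∈ HxH. This defines an infinite, connected, 2-regular graph on Q₀/H, that is, a two-way infinite path. The group Q₀ acts on it with finite kernel. The image is an infinite subgroup of D_∞, so it is isomorphic to ℤ or D_∞. ∎

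## 5. Proof of Theorem C

Put k = |A|. Implied constants may depend on ε and R. We may assume that k is large, since otherwise the trivial subgroup works.

Take S and E from (F3). By (F4), S is covered by O(1) left cosets of a nilpotent group N₀ of class c = O(1). Then T = S²∩N₀ satisfies |T| ≫ k and |T²| ≤ |S⁴| = O(|T|).

Let L be a large integer, to be fixed in terms of ε and R. By (F5) there is a symmetric set U ⊆ N₀ containing 1 with

$$|U|\gg_L k,\qquad U^{4^cL}\subseteq S^8.$$

Put N = ⟨U⟩, which is nontrivial since k is large. We have |AU|, |UB| ≤ |E||S⁹| = O(k). So A meets at most I = O_L(1) left cosets of N, and B meets at most I right cosets.

Choose a nontrivial left-normed commutator z = [u₁,…,u_w] of elements of U, with w ≥ 1 maximal. It is central in N and has word length at most 4^c in U. Hence 1, z, …, z^{L−1} ∈ S⁸.

Let Z be the maximal cyclic subgroup of the centre of N that contains z. Then N/Z is torsion-free. Moreover, A meets at most |AS⁸|/L = O(k/L) left cosets of Z, and B meets O(k/L) right cosets. These two implied constants do not depend on L.

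Split A into parts A_i along left cosets of N, and B into parts B_j along right cosets. Let α_i be |A_i| minus the number of left Z-cosets meeting A_i. Define β_j similarly, using right cosets. Then

α := ∑α_i = |A| − O(k/L), β := ∑β_j = |B| − O(k/L).

Fix L so large that α, β > 0 and

(√α+√β)² ≥ |A|+|B|+(2−ε/2)√(|A||B|).

Let M be the largest number of points of A in a left Z-coset, or of B in a right Z-coset. Translate A_i and B_j into N, project them to N/Z, and weight each point by the size of its fibre minus one. By (1) and Lemma 2,

|A_iB_j| ≥ (√α_i+√β_j)² − 2M.

By symmetry we may assume that some j satisfies β_j/β ≥ α_i/α for every i. For this j the sets A_iB_j are disjoint. Hence

$$|AB|\ge\sum_i\alpha_i\bigl(1+\sqrt{\beta/\alpha}\bigr)^2-2IM=(\sqrt\alpha+\sqrt\beta)^2-2IM.$$

Comparing with the hypothesis gives M ≫ k.

Suppose that B has M points in one right coset of Z; the other case is symmetric. Then A meets at most |AB|/M = O(1) left cosets of Z. One of these contains ≫ k points of A. By the same argument, B meets O(1) right cosets of Z. ∎

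## 6. Proof of Theorem A(b)

### 6.1 Sets of comparable size

**Proposition 6.** For each R ≥ 1 there is k(R) such that no bad pair has 1/R ≤ |B|/|A| ≤ R and |A| ≥ k(R).

*Proof.* Suppose not. An ultraproduct gives an internal bad pair (A,B) in an internal torsion-free group, with k = |A| infinite and 1/R ≤ |B|/k ≤ R. Translate so that 1 ∈ A∩B.

In this proof, "cyclic" and "line" have their internal meanings, while "finite" means standard finite. We write o(k) for a quantity whose ratio to k is infinitesimal, and st for the standard part. Earlier results apply to internal sets by transfer.

**Step 0: choosing the cyclic subgroup.** By Theorem C, there are a cyclic group K and finite decompositions along its cosets,

$$A=\bigsqcup_i x_iA_i,\qquad B=\bigsqcup_j B_jy_j,\qquad 1\in A_i,B_j\subseteq K.$$

We claim that K can be chosen with the following property.

(E) If D ≤ K is internal and of infinite index, then each coset of D contains o(k) points of each A_iB_j.

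Write K additively for the moment, and let T be the union of all the A_i and B_j. Every A_i+B_j has size O(k), and some A_i and some B_j have size ≫ k. Ruzsa's inequality therefore gives |T+T| = O(k). By (F2),

T ⊆ P = {∑ n_l v_l : |n_l| ≤ L_l},

with finitely many generators and ∏(2L_l+1) = O(k).

Let K₁ be internally generated by those v_l for which L_l is infinite. Then T meets finitely many cosets of K₁.

Let D ≤ K₁ be internal and of infinite index. One of these generators v_l then has no positive standard multiple in D. Fix all coefficients other than n_l. Only an infinitesimal proportion of the values |n_l| ≤ 4L_l give a point in a prescribed coset of D. So each coset of D contains o(k) points of the fourfold sumset 4P.

Replace K by K₁. The new pieces, translated to contain the identity, lie in T−T ⊆ 2P. This proves (E).

Write K = ⟨g⟩. Let C be the commensurator of K: the group of all x such that K ∩ xKx⁻¹ has finite index in both K and xKx⁻¹. The group C may be external. However, A∩C and B∩C are unions of finitely many pieces, so they are internal.

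**Step 1: A∪B ⊆ C.** If exactly one of A and B lies in C, the proof of Lemma 1 contradicts badness.

Suppose that neither does. Split each set into its parts inside and outside C. We claim that any two of the four resulting product sets overlap in o(k) points.

To see this, suppose x = x_i⁻¹x_{i′} ∉ C, and put D = K ∩ xKx⁻¹. Consider the points

z ∈ x_iA_iB_jy_j ∩ x_{i′}A_{i′}B_{j′}y_{j′}.

The elements x_i⁻¹zy_j⁻¹ lie in one coset of D. The elements x_{i′}⁻¹zy_{j′}⁻¹ lie in one coset of x⁻¹Dx. At least one of these two subgroups has infinite index in K. By (E), there are o(k) such points z. The case y_jy_{j′}⁻¹ ∉ C is symmetric, and the claim follows.

Applying (1) to the four products gives |AB| ≥ 2|A|+2|B|−o(k), a contradiction.

**Step 2: A∪B normalises a finite-index subgroup of K.** Each x ∈ C satisfies xg^px⁻¹ = g^q for some nonzero standard integers p, q. The formula π(x) = log|q/p| defines a homomorphism π: C → ℝ that vanishes on K. We show by compression that π vanishes on A∪B.

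Suppose not. List the sizes of the nonempty fibres of π on A and on B as

α₁ ≥ … ≥ α_m and β₁ ≥ … ≥ β_n.

Here m and n are finite, max(m,n) ≥ 2, and α₁ ≥ 2.

Suppose α_i+β_j−1 ≥ u. Apply (1) in ℝ and in the ambient group. The i largest fibres of A and the j largest fibres of B then produce at least i+j−1 fibres of AB of size at least u. Hence

$$|AB|\ge\sum_{u=1}^{\alpha_1+\beta_1-1}\max\{i+j-1:\alpha_i+\beta_j-1\ge u\}=|D_A+D_B|,$$

where D_A = {(i,t) : 1 ≤ t ≤ α_i} and D_B = {(j,t) : 1 ≤ t ≤ β_j}.

These planar lattice sets have sizes |A| and |B|, and they are not aligned. Theorem A(a) for ℤ² now gives (2), a contradiction.

So π vanishes at every x_i and y_j. Taking a common multiple of finitely many exponents, we find a standard N ≥ 1 such that A∪B normalises the cyclic group Z = ⟨g^N⟩.

**Step 3: passing to standard parts.** Let Q be the quotient of the normaliser of Z by Z. The images X, Y of A, B in Q are finite and contain 1. Give them the weights

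f(x) = st(|A∩x|/k), h(y) = st(|B∩y|/k).

Cosets with nonempty but negligible intersection are kept, with weight zero. The total weights are α = 1 and β = st(|B|/k) > 0. By (1),

Φ ≤ st(|AB|/k) ≤ α+β+min(α,β).

The preimage of a finite subgroup of Q is internal and torsion-free, and contains Z with finite index. It is therefore cyclic. Since neither A nor B lies in a line, X and Y are wide.

By Proposition 5, the group ⟨X∪Y⟩ has a finite normal subgroup with quotient ℤ or D_∞. Let K₂ be the preimage of this finite subgroup. It is cyclic.

If the quotient is ℤ, then A∪B lies in the group internally generated by K₂ and one element that normalises K₂.

If the quotient is D_∞, take two subgroups of order two that generate it. Their preimages are cyclic groups ⟨v⟩ and ⟨w⟩, each containing K₂ with index two. After inverting w if necessary, v² = w². The element u = v⁻¹w satisfies vuv⁻¹ = u⁻¹, and A∪B lies in the group internally generated by u and v.

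In both cases A∪B lies in a torsion-free group that is internally metacyclic, hence internally left-orderable. This contradicts Theorem A(a). ∎

### 6.2 The two sets in a bad pair have comparable size

We use the averaging argument of Coulhon and Saloff-Coste [CS]. Let (A,B) be an ordinary finite bad pair. We may assume that 1 ∈ A and ρ = |B|/|A| ≥ 1.

Put k₁ = max(6, k(1)). By Proposition 6, a set W of size at least k₁ that is not in a line satisfies

|W²| ≥ 3|W|−3 ≥ (5/2)|W|.

The set A^{k₁} contains A, and it has at least k₁ elements by (1). Therefore

$$|A^{2^jk_1}|\ge(5/2)^j|A|\qquad(j\ge0).$$

Choose j minimal with (5/2)^j ≥ 2ρ, and put n = 2^j k₁. Then |Aⁿ| ≥ 2|B|. Since ∑_{x∈G}|xB∩B| = |B|², some x ∈ Aⁿ satisfies |xB∖B| ≥ |B|/2.

On the other hand, each a ∈ A satisfies |aB∖B| ≤ |AB|−|B| ≤ 2|A|. Subadditivity gives |xB∖B| ≤ 2n|A|. Hence

$$\rho\le4n\le8k_1(2\rho)^\theta,\qquad \theta=\frac{\log2}{\log(5/2)}<1.$$

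So ρ is at most an absolute constant R₀. Proposition 6 then gives |A| < k(R₀). Theorem A(b) follows with k₀ = (1+R₀)k(R₀). ∎

## 7. Proof of Theorem D

Suppose that the theorem fails. After taking an ultraproduct and translating, we obtain internal sets A, B that contain 1, have the same infinite size k, and satisfy |AB| ≤ 3k+o(k). Neither set is covered by two lines. We rerun the proof of Proposition 6; Step 0 is unchanged.

There is no internal partition of A into nonempty sets A′, A″ with A′B and A″B disjoint. Otherwise Theorem A(b), applied to both products, would give |AB| ≥ 4k−6. The same holds for partitions of B.

Together with the overlap estimate of Step 1, this gives A∪B ⊆ C. It also shows that π either vanishes on both sets or is nonconstant on both.

If π vanishes on both, we form Q as in Step 3. Conclusion 1 of Proposition 5 then covers A by two lines, a contradiction.

Otherwise apply Proposition 5 to π(A), π(B) ⊂ ℝ, weighted by the standard parts of the fibre sizes divided by k. Since ℝ is torsion-free, each image has exactly two points. Write the fibres, in increasing order of π, as A₁, A₂ and B₁, B₂.

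Each of the triples

(A₁B₁, A₁B₂, A₂B₂) and (A₁B₁, A₂B₁, A₂B₂)

consists of disjoint subsets of AB. The two lower bounds for |AB| that they give by (1) add up to 6k−6. Hence

|A_iB_j| = |A_i|+|B_j|+o(k) for all i, j.

Apply Theorem A(b) to the larger fibre of A and the larger fibre B_j of B. It shows that B_j lies in a line. Since |B_j| ≥ k/2, Lemma 1 then shows that A₁ and A₂ each lie in a line. This contradiction completes the proof. ∎
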